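\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\qE{{\mathbb{E}}}
\def\qP{{\mathbb{P}}}
\def\one{{\mathbf{1}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\av}{av}

\title[Giant components in explosive percolation]{The Size of Giant Components in the Critical Window of Explosive Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the birth of the giant component in the two standard models of explosive percolation on $n$ vertices, the \textit{sum rule} and the \textit{product rule}. As our main result, we show that the sum rule skips a whole range of sizes: at any prescribed step, with high probability, the largest component has at most $n^{1/2+o(1)}$ or at least $n^{1-o(1)}$ vertices. It grows from order $n^a$ to order $n^{1-o(1)}$ in $n^{1-a+o(1)}$ steps, and every component with more than one cycle has $n^{1-o(1)}$ vertices. For the product rule, the first such component has between $n^{3/4-o(1)}$ and $n^{1-c}$ vertices, where $c>0$. Thus neither rule has the critical size $n^{2/3}$ of the classical random graph, and the two rules differ from each other.
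\end{abstract}

\maketitle

\section{\bf Introduction}

The birth of the giant component has been a central subject of random graph theory since the work of Erd\H{o}s and R\'enyi \cite{ER60}. For their process, in which uniformly random edges are added one at a time, it is understood in great detail \cite{Bo84,Lu90,JKLP93}. Much less is known when each new edge is \textit{chosen} among two random candidates.

We consider the following processes $(G_i)_{i\ge0}$ on the vertex set $\{1,\ldots,n\}$. The graph $G_0$ has no edges. At step $i+1$, four independent uniform vertices $v_1,\ldots,v_4$ are drawn. Let $C_1,\ldots,C_4$ be the orders of their components in $G_i$.
\begin{itemize}
\item The \textit{sum rule} adds the edge $v_1v_2$ if $C_1+C_2\le C_3+C_4$, and $v_3v_4$ otherwise.
\item The \textit{product rule} adds $v_1v_2$ if $C_1C_2\le C_3C_4$, and $v_3v_4$ otherwise.
\end{itemize}
Loops and multiple edges are allowed. In simulations, the transition of these two \textit{Achlioptas processes} is so abrupt that it is called \textit{explosive percolation} \cite{ADS09}.

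Denote by $L(i)$ the order of the largest component of $G_i$, and put
\[
\tau(k)=\min\{i: L(i)\ge k\},\qquad \chi(i)=\frac1n\sum_{\Gamma}|\Gamma|^2,
\]
where $\Gamma$ runs over the components of $G_i$. The quantity $\chi(i)$ is the \textit{susceptibility}, and $\chi(i)\le L(i)$. The \textit{excess} of a component is its number of edges minus its number of vertices. Components of positive excess are called \textit{complex}. For $\ell\ge1$, let $S_n^{(\ell)}$ be the order, at its creation, of the first component of excess at least $\ell$. An event holds \textit{whp} if its probability tends to $1$ as $n\to\infty$.

In this paper we ask how many steps the birth of the giant takes, which orders can be seen at a given step, and how large the complex components are when they appear.

\subsection{\bf Related works}

Erd\H{o}s and R\'enyi described their transition as a ``double jump'' from order $\ln n$ to $n^{2/3}$ and then to $n$. Bollob\'as \cite{Bo84} and {\L}uczak \cite{Lu90} showed that no order is skipped: for each $0<a<1$ there is a step at which whp $L=n^{a+o(1)}$. The critical window lasts about $n^{2/3}$ steps, and the first complex components have about $n^{2/3}$ vertices \cite{JKLP93}. Janson \cite{Ja2000} followed the components according to their excess. Ravelomanana \cite{Ra06}, whose paper is our starting point, proved that on average about $(12\ell)^{1/3}n^{2/3}$ vertices ever lie in a component of excess $\ell$, for $1\ll\ell\ll n$.

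The scale $n^{2/3}$ persists for all \textit{bounded-size} rules, which treat all orders above a constant alike. See Bhamidi, Budhiraja and Wang \cite{BBW14} and Riordan and Warnke \cite{RW17}.

The sum and product rules are not of this kind. Achlioptas, D'Souza and Spencer \cite{ADS09} inferred from simulations that, under the product rule, $L$ passes from $\sqrt n$ to $n/2$ in $O(n^{2/3})$ steps. Riordan and Warnke disproved this. For both rules, their result \cite[Theorem 7]{RW12} says that for fixed $0\le a<b$ and any $h=o(n)$,
\begin{equation}\label{eq:RW}
\text{whp there is no $i$ with $L(i)\le an$ and $L(i+h)\ge bn$.}
\end{equation}
They also proved \cite{RW15} that the distribution of component orders after $tn$ steps has a deterministic limit, for fixed $t$ up to the blow-up of the susceptibility. These results do not determine what happens while $L$ is a power of $n$.

That regime has been studied numerically. Grassberger \textit{et al.}~\cite{GCBSP11} observed that the distribution of $L$ has two peaks near the transition. Li, Wang and Deng \cite{LWD23} distinguished the width of the window from the fluctuations of its position, and estimated different exponents for the two rules. Other simulations \cite{SH17} placed the two rules in the same universality class.

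\subsection{\bf Our results}

Throughout the paper $n$ is large and
\begin{equation}\label{eq:omega}
\lambda=3\cdot10^4\sqrt{\ln n},\qquad \omega=e^{7\lambda},\qquad N=\lfloor n/\omega^2\rfloor .
\end{equation}
Thus $\omega=n^{o(1)}$ and $N=n^{1-o(1)}$. We have not tried to optimize the constants.

\medskip
\noindent$\bullet$ Our first result gives the width of the critical window of the sum rule, up to factors $e^{O(\sqrt{\ln n})}$.

\begin{theorem}\label{WINDOW}
For the sum rule:
\begin{enumerate}
\item[(i)] whp $L(i)\le\omega\chi(i)$ for all $i$;
\item[(ii)] whp $\tau(N)-\tau(k)\le\omega^5n/k$ for all $1\le k\le N$;
\item[(iii)] if $1\le k=k(n)\le N/(4\omega)$, then whp $\tau(N)-\tau(k)\ge n/(\omega k)$;
\item[(iv)] whp some single edge increases $L$ by at least $n/\omega^{10}$.
\end{enumerate}
\end{theorem}

In particular, $L$ passes from $\sqrt n$ to $N$ in $n^{1/2+o(1)}$ steps. So the behaviour proposed in \cite{ADS09} does occur for the sum rule, once $n/2$ is replaced by $n^{1-o(1)}$.

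\medskip
\noindent$\bullet$ The position of this window fluctuates by at least order $\sqrt n$. This leads to our main theorem: the sum rule really does skip orders of magnitude.

\begin{theorem}\label{GAP}
For the sum rule, as $n\to\infty$,
\[
\sup_{m\ge0}\ \qP\big(\omega^6\sqrt n\le L(m)<N\big)\to0 .
\]
Moreover, for each $0<p<1$ there is a sequence $m=m(n)$ such that
\[
\qP\big(L(m)\ge N\big)\to p\quad\text{and}\quad\qP\big(L(m)<\omega^6\sqrt n\big)\to1-p .
\]
\end{theorem}

\medskip
\noindent$\bullet$ We then turn to complex components, for which the classical exponent is $2/3$.

\begin{theorem}\label{SUM}
For the sum rule, whp every complex component of every $G_i$ has more than $n/\omega^{24}$ vertices. If $1\le\ell=o(n)$, then in probability
\[
\frac{\ln S_n^{(\ell)}}{\ln n}\to1\qquad\text{and}\qquad\frac{S_n^{(\ell)}}{n}\to0 .
\]
\end{theorem}

\begin{theorem}\label{PRODUCT}
There is a constant $c>0$ such that, for the product rule, whp
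\[
\frac{n^{3/4}}{\ln^{12}n}\le S_n^{(1)}\le n^{1-c}.
\]
\end{theorem}

The mechanism behind Theorem \ref{WINDOW} is the following. Suppose that only a small fraction of the vertices lie in large components. An edge which creates a component of a new order $x$ is then accepted mostly because its rival touches a component which already has order at least $x$. The population of each new scale must therefore grow exponentially from a tiny seed, which is slow. While it grows, nearly all the vertices of the previous scale have time to move up. So very few vertices are left behind at each scale.

We use two known ideas. Counting the merges forced inside a set of large components goes back to Friedman and Landsberg \cite{FL09} and to \cite[Lemma 4]{RW12}. The lower bound on the fluctuations adapts Wilson's ``bystander'' argument for random $k$-SAT \cite{Wi02}.

\subsection{\bf Outline of the paper}
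Section 2 bounds, from both sides, the speed at which vertices enter large components. In Section 3 we iterate these bounds over all scales and prove Theorems \ref{WINDOW} and \ref{GAP}. Section 4 deals with complex components.

\section{\bf Counting the vertices in large components}

Write $\qE_i$ and $\qP_i$ for expectation and probability given the first $i$ steps. Under $\qP_i$, the orders $C_1,\ldots,C_4$ are independent copies of a variable $C$ with mean $\chi(i)$. For real $x>0$, put
\begin{gather*}
\alpha_i(x)=\qP_i(C\ge x),\qquad I_i(x)=\frac1n\sum_{r<i}\alpha_r(x),\\
M_i(x)=\qE_i\min(C,x)=\int_0^x\alpha_i(y)\,dy .
\end{gather*}
All three quantities are nondecreasing in $i$. As functions of $x$, $M_i(x)$ is nondecreasing, while $\alpha_i(x)$, $I_i(x)$ and $M_i(x)/x$ are nonincreasing.

We need two standard martingale bounds. The second is Lenglart's inequality.

\begin{lemma}\label{MART}
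{\rm(a)} Let $\xi_r\in[0,1]$ be adapted, and fix $i$. With probability at least $1-n^{-6}$, for all $j>i$,
\[
\sum_{r=i}^{j-1}\xi_{r+1}\ge\frac12\sum_{r=i}^{j-1}\qE_r\xi_{r+1}-6\ln n .
\]
{\rm(b)} Let $W_r\ge0$ and $b_r\ge0$ be adapted, with $W_0=0$ and $\qE_rW_{r+1}\le W_r+b_r$. For $a,b>0$,
\[
\qP\Big(\exists i:\ W_i\ge a\ \text{ and }\ \sum_{r<i}b_r\le b\Big)\le\frac ba .
\]
\end{lemma}

\begin{proof}
Both follow from the maximal inequality for nonnegative supermartingales. For (a), use $\qE_re^{-\xi_{r+1}}\le\exp(-\frac12\qE_r\xi_{r+1})$. For (b), use $W_i+b-\sum_{r<i}b_r$, stopped at the first $i$ with $\sum_{r\le i}b_r>b$.
\end{proof}

In the rest of this section and in Section 3, the process follows the sum rule.

\begin{lemma}\label{MERGE}
Whp the following holds for all $i<j\le n^2$, all integers $k\le n$ and all real $0<x\le k$. If $a=\alpha_i(x)$ satisfies $an\ge k\ln^2n$ and $\alpha_j(k)\le a/2$, then
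\[
j-i\le\frac{20\,n}{xa^3}.
\]
\end{lemma}

\begin{proof}
We may assume that $x$ is an integer. Let $U$ be the union of the components of $G_i$ of order at least $x$. Between steps $i$ and $j$, at least $an/2$ vertices of $U$ lie in components of order less than $k$. So at each of these steps, with probability at least $(a/2)^2(a-k/n)^2\ge a^4/5$, each offered edge joins two vertices of $U$ in different components. The number of components meeting $U$ then decreases, which can happen at most $an/x$ times.

Apply Lemma \ref{MART}(a) to the $O(n^4)$ triples $(i,x,k)$. It gives $(j-i)a^4/10\le an/x+6\ln n\le2an/x$.
\end{proof}

Taking $i=0$ and $x=1$, we see that whp
\begin{equation}\label{eq:end}
\alpha_j\big(\lfloor n/\ln^2n\rfloor\big)>1/2\qquad\text{for all }j>20n .
\end{equation}

The next lemma shows that components of order at least $2K$ make the smaller ones merge. Their effect is measured by $I(2K)$.

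\begin{lemma}\label{SWEEP}
Whp the following holds for all $i<j\le n^2$, all integers $K\le n$ and all $0<\delta<1$. Put $y=M_i(K/4)/(K/4)$. If $\delta y\ge8K\ln^2n/n$ and
\[
I_j(2K)-I_i(2K)\ge\frac{13000}{K\delta y},
\]
then $\alpha_j(K)\ge(1-\delta)y$.
\end{lemma}

\begin{proof}
Write $I_r=I_r(2K)$, and put
\[
D_r=K^{-1}\qE_r\big[C\one_{C<K}\big],\qquad Z_r=\alpha_r(K)+D_r/2 .
\]
Thus $Z_r$ is the mean weight of a vertex, when a vertex in a component of order $a$ has weight $a/(2K)$ for $a<K$ and weight $1$ otherwise. Hence $Z_r\le 1$ and $0\le Z_{r+1}-Z_r\le2K/n$.

If $C_1,C_2<K$ and $C_3\ge2K$, the edge $v_1v_2$ is added. If it joins different components, $Z$ increases by at least $C_1C_2/(Kn)$. Pairs in the same component contribute at most $K^3D_r/n$ to $\qE_r[C_1C_2\one_{C_1,C_2<K}]=K^2D_r^2$. Therefore
\[
\qE_rZ_{r+1}-Z_r\ge\frac{K}{2n}\,\alpha_r(2K)D_r^2\qquad\text{if }D_r\ge2K/n .
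\]
By Lemma \ref{MART}(a), whp, for all $K$ and all $s\le t\le n^2$,
\begin{equation}\label{eq:Z}
Z_t-Z_s\ge\frac K4D^2(I_t-I_s)-\frac{12K\ln n}{n}
\end{equation}
whenever $D_r\ge D\ge2K/n$ for $s\le r<t$.

We first prove a claim. \textit{Let $d\ge K\ln^2n/n$. Suppose that on an interval $J\subset[0,n^2)$ of steps we have $D_r\ge d$, and that $\alpha_r(K)$ varies by at most $4d$. Then}
\begin{equation}\label{eq:claim}
\frac1n\sum_{r\in J}\alpha_r(2K)\le\frac{804}{Kd}.
\end{equation}
Indeed, let $r_0=\min J$ and $Z'_r=Z_r-\alpha_{r_0}(K)$. On $J$, the sequence $Z'_r$ is nondecreasing and $d/2\le Z'_r\le4d+D_r/2\le5D_r$. Cut $J$ into the intervals $[s,t]$ on which $w\le Z'_r<2w$, for $w=d/2,d,2d,\ldots$ On such an interval, (\ref{eq:Z}) with $D=w/5$ gives $I_t-I_s\le200/(Kw)$. Hence $I_{t+1}-I_s\le201/(Kw)$. Summing over $w$ proves (\ref{eq:claim}).

Now put $g_r=y-\alpha_r(K)$, which is nonincreasing and at most $y$. For $r\ge i$,
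\[
y\le\qE_r\min(4C/K,1)\le\alpha_r(K)+4D_r ,
\]
so $D_r\ge g_r/4$. Suppose that $g_j>\delta y$. Cut $[i,j)$ into the intervals on which $h<g_r\le2h$, for $h=y/2,y/4,\ldots$ Only values $h>\delta y/2$ occur, and (\ref{eq:claim}) applies to each interval with $d=h/4$. Summing over $h$ gives $I_j-I_i\le12864/(K\delta y)$, a contradiction.
\end{proof}

We now show that a new scale fills slowly. With $\lambda$ as in (\ref{eq:omega}), put
\[
\eps=e^{-\lambda},\qquad\Lambda=\lambda/4000 .
\]

\begin{lemma}\label{SLOW}
Whp the following holds for all $i\le n^2$ and every $k\le\eps^3n$ which is a power of $4$. If $\alpha_i(k)\le\eps$ and $M_i(k)I_i(k)\le3\Lambda$, then
\[
\alpha_i(4k)\le\eps^{1/8}\alpha_i(k).
\]
\end{lemma}

\begin{proof}
Let $\av$ denote the average over the $2k$ integers $x\in(2k,4k]$.

\textit{Step 1: the drift.} Merging components of orders $a$ and $b$ increases $n\alpha(x)$ by
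\[
\varphi_x(a,b)=a\one_{a<x\le a+b}+b\one_{b<x\le a+b}.
\]
We distinguish whether or not the rejected edge touches a component of order at least $x$. This gives
\begin{equation}\label{eq:drift}
\qE_r\alpha_{r+1}(x)\le\alpha_r(x)\Big(1+\frac{g_r(x)}n\Big)+\frac{e_r(x)}n,
\end{equation}
where
\begin{align*}
g_r(x)&=4\,\qE_r\varphi_x(C_1,C_2),\\
e_r(x)&=2\,\qE_r\big[\varphi_x(C_1,C_2)\one_{C_3,C_4<x}\one_{C_3+C_4\ge C_1+C_2}\big].
\end{align*}

Let $a\ge b$. If $\varphi_x(a,b)>0$, then $a>k$. Each term of $\varphi_x$ is less than $4k$, and the first is nonzero for at most $\min(b,2k)$ values of $x$. Hence
\[
\av\varphi_x(a,b)\le8\min(b,k)\one_{a>k}.
\]
Next let $c\ge d$ with $c+d\ge a+b$. If $\varphi_x(a,b)\one_{c<x}>0$, then $c<x\le c+d$, so $c>k$ and $d<4k$. The first term of $\varphi_x$ now contributes for at most $\min(b,d)$ values of $x$. The second contributes for at most $d$ values, and only if $b<4k$. So each term sums to at most $4k\min(b,d)$, and
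\[
\av\big[\varphi_x(a,b)\one_{c<x}\big]\le16\min(b,d,k)\one_{a,c>k}.
\]
The probability that $\max(C_1,C_2)>k$ and $\min(C_1,C_2)\ge y$ is at most $2\alpha_r(k)\alpha_r(y)$. Integrating over $0<y<k$, we obtain
\begin{equation}\label{eq:ge}
\av g_r\le64\,\alpha_r(k)M_r(k),\qquad\av e_r\le128\,\alpha_r(k)^2\int_0^k\alpha_r(y)^2dy .
\end{equation}

\textit{Step 2: the seed is small.} Assume the conclusion of Lemma \ref{MERGE}, and let $i$ satisfy the hypotheses of the present lemma. Write $u=\alpha_i(k)$, $M=M_i(k)$ and $I=I_i(k)$. We may assume that $u>0$.

For $r<i$ put $T_r=(i-r)/n$. By Lemma \ref{MERGE},
\[
\alpha_r(y)\le\max\Big\{2\eps,\ \Big(\frac{20}{yT_r}\Big)^{1/3}\Big\}\qquad(0<y\le k).
\]
Split the integral at the point where the second bound equals $h=\sqrt{60/(MT_r)}$. This yields
\[
\int_0^k\alpha_r(y)^2dy\le2\eps M+\frac{60}{hT_r}+hM\le2\eps M+16\sqrt{M/T_r}.
\]
Separating the terms with $T_r\le I/u$ from the others, we also find
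\[
\frac1n\sum_{r<i}\alpha_r(k)T_r^{-1/2}\le3\sqrt{uI}.
\]
Since $u\le\eps$ and $MI\le3\Lambda$, it follows from (\ref{eq:ge}) that
\begin{equation}\label{eq:seed}
\frac1n\sum_{r<i}\av e_r\le128u\big(2\eps MI+48\sqrt{uMI}\big)\le\eps^{2/5}u .
\end{equation}

\textit{Step 3: the growth of the seed.} For all $s\ge0$ define
\[
W_s=\av\Big[\alpha_s(x)\prod_{r<s}\Big(1+\frac{g_r(x)}n\Big)^{-1}\Big].
\]
Then $W_0=0$, and $\qE_rW_{r+1}\le W_r+n^{-1}\av e_r$ by (\ref{eq:drift}). Apply Lemma \ref{MART}(b) with $a=2^{-m}\eps^{1/4}$ and $b=2^{-m}\eps^{2/5}$, for every $k$ and every integer $0\le m\le\log_2n$. The total exceptional probability is $O(\eps^{3/20}\ln^2n)=o(1)$.

Outside the exceptional event, take $i$ as in Step 2 and choose $m$ with $2^{-m-1}<u\le2^{-m}$. By (\ref{eq:seed}), $W_i\le2\eps^{1/4}u$. On the other hand, (\ref{eq:ge}) shows that at least half of the values of $x$ satisfy $n^{-1}\sum_{r<i}g_r(x)\le128MI\le384\Lambda$. Hence
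\[
\alpha_i(4k)\le2e^{384\Lambda}W_i\le4\eps^{1/4-0.096}u\le\eps^{1/8}u. \qedhere
\]
\end{proof}

\section{\bf Width of the window and forbidden orders}

\subsection{Technical lemmas}

For $k_j=4^j\le\eps^3n$, define
\[
s_j=\min\{i:M_i(k_j)I_i(k_j)\ge\Lambda\},\qquad m_j=M_{s_j}(k_j).
\]
Informally, $s_j$ is the step at which the process is ready to leave the scale $k_j$, and $m_j/k_j$ is the fraction of the vertices which have reached that scale.

\begin{lemma}\label{FRONT}
Whp $m_j\ge\eps^2k_j/2$ for all $j$ with $k_j\le\eps^3n$.
\end{lemma}

\begin{proof}
Assume the conclusions of Lemmas \ref{MERGE}--\ref{SLOW}. By (\ref{eq:end}), $s_j=O(\Lambda n)\le n^2$. One step at most doubles $M(k_j)$, and increases $I(k_j)$ by at most $1/n$. So
\begin{equation}\label{eq:over}
\Lambda\le m_jI_{s_j}(k_j)\le2\Lambda+2\le3\Lambda .
\end{equation}
Put $y_j=M_{s_j}(k_j/2)/(k_j/2)$. Then $y_0=1$ and
\begin{equation}\label{eq:ym}
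k_jy_j/2\le m_j\le k_jy_j .
\end{equation}

First, we always have $m_{j+1}\ge m_j/3$. This is clear if $s_{j+1}\ge s_j$. Otherwise $I_{s_{j+1}}(k_{j+1})\le I_{s_j}(k_j)$, and it follows from (\ref{eq:over}). Hence
\begin{equation}\label{eq:crude}
y_{j+1}\ge y_j/24 .
\end{equation}

Next, with $\delta=52000/\Lambda$, we claim that
\begin{equation}\label{eq:fine}
y_{j+1}\ge(1-\delta)y_j\qquad\text{if }\eps^2\le y_j\le\eps .
\end{equation}
We may assume that $y_{j+1}\le y_j$. Then (\ref{eq:over}) and (\ref{eq:ym}) give
\[
I_{s_{j+1}}(k_{j+1})\ge\frac{\Lambda}{4k_jy_j}.
\]
For $i\le s_j$ we have $\alpha_i(k_j)\le y_j\le\eps$, so Lemma \ref{SLOW} applies at all these steps. Summing over them,
\[
I_{s_j}(k_{j+1})\le\eps^{1/8}I_{s_j}(k_j)\le\frac{6\eps^{1/8}\Lambda}{k_jy_j}.
\]
Thus $s_{j+1}>s_j$. With $K=2k_j$, so that $2K=k_{j+1}$, we get
\[
I_{s_{j+1}}(2K)-I_{s_j}(2K)\ge\frac{\Lambda}{4Ky_j}=\frac{13000}{K\delta y_j}.
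\]
Also $\delta y_j\ge8K\ln^2n/n$. Lemma \ref{SWEEP} now yields $y_{j+1}\ge\alpha_{s_{j+1}}(K)\ge(1-\delta)y_j$, which is (\ref{eq:fine}).

Our choice of $\lambda$ ensures that $2\delta\ln n\le\lambda/2$. Since $j\le\ln n$, we have $(1-\delta)^j\ge\eps^{1/2}$. Use (\ref{eq:crude}) when $y_j>\eps$ and (\ref{eq:fine}) otherwise. By induction, $y_j\ge(\eps/24)(1-\delta)^j\ge\eps^2$. The lemma follows from (\ref{eq:ym}).
\end{proof}

The graph $G_{\lfloor n/10\rfloor}$ is contained in the graph of all offered edges, which is a subcritical classical random multigraph with at most $n/5$ edges. So whp its components have order $O(\ln n)$ and none is complex \cite{ER60,JKLP93}. Together with (\ref{eq:end}), this shows that whp
\begin{equation}\label{eq:range}
n/10\le\tau(N)\le20n+1 .
\end{equation}

\begin{lemma}\label{IDLE}
If $1\le h=o(\sqrt n)$, then $\sup_m\qP\big(m<\tau(N)\le m+h\big)\to0$.
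\end{lemma}

\begin{proof}
Consider the first $R=21n$ quadruples of vertices. Call one of them \textit{idle} if its four vertices are distinct and occur in no other of these quadruples. The number $J$ of idle quadruples has mean $(e^{-336}+o(1))R$. Changing one quadruple changes $J$ by at most $9$. By the bounded differences inequality, $J/R\to e^{-336}$ in probability.

Condition on the ordered list of idle quadruples and on the ordered list of the others. All interleavings of the two lists are equally likely. An idle step creates a component of order $2$ and affects no other decision among the first $R$. So there is a number $r$, determined by the conditioning, with this property: if $\tau(N)=t\le R$, then exactly $r$ of the first $t$ quadruples are not idle.

The number of non-idle quadruples among the first $t$ is hypergeometric. If $J/R$ is close to $e^{-336}$ and $t$ is in the range (\ref{eq:range}), its variance is of order $n$. It then takes each value with probability $O(n^{-1/2})$. Summing over $t$, the probability in the lemma is $O(h/\sqrt n)+o(1)$, uniformly in $m$.
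\end{proof}

\subsection{\bf Proof of Theorem \ref{WINDOW}}

Assume the conclusions of Lemmas \ref{MERGE}, \ref{SLOW} and \ref{FRONT}. Recall that $\omega=\eps^{-7}$.

(i) If $\chi(i)>\eps^6n/8$, there is nothing to prove. Otherwise $i\le20n$ by (\ref{eq:end}). Let $k=k_j$ be the least power of $4$ exceeding $2\chi(i)/\eps^2$, so that $k\le8\chi(i)/\eps^2\le\eps^4n$. By Lemma \ref{FRONT},
\[
M_i(k)\le\chi(i)<\eps^2k/2\le m_j .
\]
Hence $i<s_j$, that is, $M_i(k)I_i(k)<\Lambda$. Also $\alpha_i(k)\le\chi(i)/k<\eps$.

Lemma \ref{SLOW} gives $\alpha_r(4k)\le\eps^{1/8}\alpha_r(k)$ for all $r\le i$. Thus $M_i(4k)I_i(4k)\le4\eps^{1/8}\Lambda$, and the lemma applies again at the scale $4k$. We apply it $h=\lceil8\ln n/\lambda\rceil$ times, which is allowed because $4^h\le1/\eps$. We obtain $\alpha_i(4^hk)<1/n$. Therefore
\[
L(i)<k/\eps\le8\chi(i)/\eps^3\le\omega\chi(i).
\]

(ii) Let $i=\tau(k)$. We may assume that $L(i)<N$. Put $x=L(i)/(2\omega)$. By (i),
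\[
L(i)/\omega\le\chi(i)\le x+L(i)\alpha_i(x),
\]
so $\alpha_i(x)\ge1/(2\omega)$, while $x\ge k/(2\omega)$. Lemma \ref{MERGE}, with $N$ in place of $k$, gives $\tau(N)-1-i\le20(2\omega)^4n/k$. This proves (ii).

(iii) One step at most doubles $L$, so $\chi(\tau(k))\le2k$. By (i), whp $\chi(\tau(N))\ge N/\omega\ge4k$. One step increases $\chi$ by at most $2(C_1C_2+C_3C_4)/n$. This has conditional mean $4\chi^2/n\le64k^2/n$ as long as $\chi<4k$. By Markov's inequality, $\chi$ reaches $4k$ within $n/(\omega k)$ steps after $\tau(k)$ with probability at most $32/\omega$.

(iv) By (ii) with $k=N/4$, $L$ increases by at least $N/2$ in at most $5\omega^7$ steps. One of these steps increases it by at least $N/(10\omega^7)\ge n/\omega^{10}$. \qed

\subsection{\bf Proof of Theorem \ref{GAP}}

Put $k=\omega^6\sqrt n$. If $k\le L(m)<N$, then $\tau(k)\le m<\tau(N)$. On the event of Theorem \ref{WINDOW}(ii), this implies that
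\[
m<\tau(N)\le m+\sqrt n/\omega .
\]
By Lemma \ref{IDLE}, the probability tends to $0$ uniformly in $m$.

For the second assertion, let $m$ be the least integer with $\qP(\tau(N)\le m)\ge p$. Lemma \ref{IDLE} with $h=1$ shows that $\qP(L(m)\ge N)=\qP(\tau(N)\le m)\to p$. The other limit follows from the first assertion. \qed

\section{\bf Creation of complex components}

A complex component can arise from non-complex ones in two ways. An edge is added inside a unicyclic component, or an edge joins two unicyclic components. For both rules we first bound the number of cycles, and then the probability of these two transitions.

\subsection{The sum rule: proof of Theorem \ref{SUM}}

Let $c_i(v)$ be the order of the component of $v$ in $G_i$ if this order is less than $N$, and $0$ otherwise. We claim that whp
\begin{equation}\label{eq:life}
\sum_{i\ge0}c_i(v)\le\omega^7n\qquad\text{for every vertex }v .
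\end{equation}
By Theorem \ref{WINDOW}(ii), at most $\omega^5n/k$ steps $i<\tau(N)$ have $k\le L(i)<2k$. So the steps $i<\tau(N)$ contribute $O(\omega^5n\ln n)$.

Now let $i\ge\tau(N)$ and $c_i(v)>0$. If $v_1$ is in the component of $v$ and $v_2,v_3,v_4$ are in a fixed largest component, then $v_1v_2$ is added. So $c_{i+1}(v)=0$ with probability at least $(c_i(v)/n)(N/n)^3$. This change happens only once. By Lemma \ref{MART}(a), whp the steps $i\ge\tau(N)$ contribute $O(\omega^6n\ln n)$ for every $v$. This proves (\ref{eq:life}).

Step $i+1$ adds an edge inside a component of order less than $N$ with probability at most $2n^{-2}\sum_vc_i(v)$. By (\ref{eq:life}) and Lemma \ref{MART}(b), whp fewer than $\omega^8$ such edges are ever added. Mark one end of each of them.

Put $K=n/\omega^{24}$, and let $U_i$ be the number of vertices in unicyclic components of $G_i$ of order at most $K$. Each such component contains a marked vertex. Hence whp $U_i\le\omega^8K$ for all $i$, and $\sum_iU_i\le\omega^{15}n$. The first complex component of order at most $K$ is created at step $i+1$ with conditional probability at most $2U_i^2/n^2$. Whp
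\[
\sum_i2U_i^2/n^2\le2\omega^{23}K/n=2/\omega .
\]
By Lemma \ref{MART}(b) with $a=1$, whp no such component is ever created.

It remains to show that $S_n^{(\ell)}/n\to0$. Fix $0<\delta<1/3$ and put $h=\lceil\sqrt{n\ell}\,\rceil$, so that $h=o(n)$ and $h/\ell\to\infty$. At step $\tau(\delta n)$, the largest component has between $\delta n$ and $2\delta n$ vertices. Each of the next $h$ steps draws all four vertices in this set with probability at least $\delta^4$. Whp more than $\ell$ of them do, and a component of excess at least $\ell$ then exists. By (\ref{eq:RW}), whp we still have $L<3\delta n$. \qed

\subsection{The product rule: proof of Theorem \ref{PRODUCT}}

Let $\sigma$ be the step at which the first complex component is created. Then $\sigma\le n+1$, and $\sigma\ge n/10$ whp by the argument before (\ref{eq:range}). For $i<\sigma$ put $T_i=(\sigma-i)/n$.

\begin{lemma}\label{TAIL}
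Whp, for all $i<\sigma$,
\[
\alpha_i(x)^3\le\frac{16\ln n}{xT_i}\quad(x>0),\qquad\alpha_i(x)^3\le\frac{16}{xT_i}\quad(0<x\le\sqrt n).
\]
\end{lemma}

\begin{proof}
We may round $x$ up to an integer and assume that $a=\alpha_i(x)>0$. Then $an/x\ge1$. Let $U$ be the union of the components of $G_i$ of order at least $x$. A step before $\sigma$ with all four vertices in $U$ decreases the number of tree components meeting $U$, and no step increases that number. By Lemma \ref{MART}(a), whp, for all $i$ and $x$,
\[
nT_ia^4\le2an/x+14\ln n .
\]
This gives the first bound, and also the second if $an/x\ge\ln n$. If $an/x<\ln n$ and $x\le\lceil\sqrt n\,\rceil$, then $xT_ia^3\le2x^4\ln^3n/n^3\le1$.
\end{proof}

\noindent\textit{The lower bound.} By Lemma \ref{TAIL},
\[
H_i:=\qE_iC^{1/3}=1+\frac13\int_1^n\alpha_i(x)x^{-2/3}dx=O\big(T_i^{-1/3}\ln^{4/3}n\big).
\]
Consider an ordered pair of components, possibly equal, of orders $a$ and $b$. An edge between them is accepted only if its rival has product at least $ab$. By Markov's inequality, this has probability at most $H_i^2(ab)^{-1/3}$. So the added edge has its ends in this pair with probability at most
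\begin{equation}\label{eq:pair}
2H_i^2(ab)^{2/3}/n^2 .
\end{equation}
In particular, step $i+1$ closes a cycle with probability at most $2H_i^3/n$. Whp these probabilities sum to $O(\ln^5n)$ over $i<\sigma$. By Lemma \ref{MART}(b), whp fewer than $\ln^6n$ cycles are closed before $\sigma$.

Put $K=n^{3/4}/\ln^{12}n$. Sum (\ref{eq:pair}) over the pairs of unicyclic components of order at most $K$, and over $i<\sigma$. Since $\sum_{i<\sigma}T_i^{-2/3}=O(n)$, the result is whp
\[
O\big(K^{4/3}n^{-1}\ln^{12+8/3}n\big)=O\big(\ln^{-4/3}n\big).
\]
By Lemma \ref{MART}(b) with $a=1$, whp $S_n^{(1)}>K$.

\medskip
\noindent\textit{The upper bound.} As in the proof of continuity in \cite{RW12}, we show that vertices are left behind at intermediate scales, here in a scale-invariant form. We prove that for suitable constants $\gamma>0$ and $X_0$, whp
\begin{equation}\label{eq:decay}
\alpha_\sigma(y)\le(X_0/y)^\gamma\qquad\text{for all integers }1\le y\le n^{1/100}.
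\end{equation}
This gives $L(\sigma)=O(n^{1-\gamma/100})$, as required.

We shall choose constants $\delta<1$ and $D>1$, then $\gamma\le1/4$ with $D^\gamma\le2$, and finally a large $X_0$. The implicit constants below depend on none of these.

Suppose that (\ref{eq:decay}) fails. Let the integer $X\le n^{1/100}$ maximize $X^\gamma\alpha_\sigma(X)$, and put $a=\alpha_\sigma(X)$ and $x=X/D$. Then $X>X_0$, $a\ge x^{-1/4}/2$, and
\begin{equation}\label{eq:record}
\alpha_\sigma(y)\le a(X/y)^\gamma\qquad(0<y\le X).
\end{equation}
We rescale orders, masses and time by setting
\[
z=C/x,\qquad\langle f\rangle_i=a^{-1}\qE_if(z),\qquad\Delta=xa^3/n,\qquad\theta_i=(\sigma-i)\Delta .
\]
Let $i_0=\sigma-\lceil500/\Delta\rceil$, which is nonnegative if $X_0$ is large. For $i_0\le i\le\sigma$, (\ref{eq:record}) gives
\begin{equation}\label{eq:t1}
\langle\one_{z\ge y}\rangle_i\le2\max(1,y^{-1/4})\qquad(y>0).
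\end{equation}
For $i<\sigma$, Lemma \ref{TAIL} gives
\begin{equation}\label{eq:t2}
\langle\one_{z\ge y}\rangle_i\le\Big(\frac{16}{\theta_iy}\Big)^{1/3}\qquad(0<y\le\sqrt n/x).
\end{equation}
Use (\ref{eq:t1}) for $y\le1/\theta_i$ and (\ref{eq:t2}) beyond. We get $\langle\min(z,\sqrt n/x)^{3/10}\rangle_i=O(\theta_i^{-3/10})$. Since $x^2\le\sqrt n$, Markov's inequality for the orders truncated at $\sqrt n$ yields
\[
\qP_i(C_3C_4\ge x^2w)=O\big(a^2\theta_i^{-3/5}w^{-3/10}\big)\qquad(0<w\le1).
\]

Write $\bar z=\min(z,1)$, and note that $\langle\bar z^{\,7/10}\rangle_i=O(1)$ by (\ref{eq:t1}). Suppose that $f(z+z')-f(z)\le\psi(z)\bar z'$ for all $z,z'>0$, where $\psi\ge0$. By the last display, applied with $w=\bar z\bar z'$, the drift of $\langle f\rangle_i$ is at most
\begin{equation}\label{eq:gen}
O(\beta_i)\,\big\langle z\,\bar z^{\,-3/10}\psi(z)\big\rangle_i,\qquad\text{where }\beta_i=\Delta\theta_i^{-3/5}.
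\end{equation}
Here $\sum_{i_0\le i<\sigma}\beta_i=O(1)$.

We apply this to $f=\bar z$ and to $f=-e^{-z}\one_{z\ge\delta}$. For each deterministic value of $X$, both sequences $\qE_if(C/x)$ have increments $O(x/n)$. By Azuma's inequality, whp their martingale parts stay below $n^{-2/5}$ in absolute value up to step $n+1$, for all $X\le n^{1/100}$. So on every interval of steps, $\langle f\rangle_i$ changes by the sum of its drifts plus $o(1)$.

By (\ref{eq:t2}), $\langle\bar z\rangle_{i_0}\le\frac32(16/500)^{1/3}<1/2$, whereas $\langle\bar z\rangle_\sigma\ge1$. Use (\ref{eq:gen}) with $\psi=\one_{z<1}$. It shows that $\langle z^{7/10}\one_{z<1}\rangle_{i_1}$ is at least a positive absolute constant at some step $i_1\in[i_0,\sigma)$. By (\ref{eq:t1}), the part $z<\delta$ contributes $O(\delta^{9/20})$. We can therefore fix $\delta$ so that
\[
Y_i:=\langle e^{-z}\one_{z\ge\delta}\rangle_i
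\]
is at least a positive absolute constant at $i=i_1$.

Next use (\ref{eq:gen}) with $\psi=e^{-z}\one_{z\ge\delta}$. Let $R\ge1$ be a fixed integer, and split the mean at $z=R$. While $Y_i\le e^{1-R}$, the drift of $-Y_i$ is at most $O(\beta_iRe^{-R})$. Hence a descent of $Y$ from $e^{1-R}$ to $e^{-R}$ uses steps whose weights $\beta_i$ sum to at least a constant times $1/R$. The total weight is $O(1)$ and $\sum1/R$ diverges. So $Y_\sigma\ge\eta$ for an absolute constant $\eta>0$.

Fix $D$ with $2e^{-D}\le\eta/2$. Then (\ref{eq:t1}) and (\ref{eq:record}) give
\[
\frac\eta2\le\langle\one_{\delta\le z<D}\rangle_\sigma=\frac{\alpha_\sigma(\delta x)-a}{a}\le\Big(\frac D\delta\Big)^\gamma-1 .
\]
This is false if $\gamma$ is small enough, which proves (\ref{eq:decay}). \qed

\section{\bf Conclusion}

We have studied explosive percolation while the largest component is a power of $n$. Under the sum rule, the giant component is born with $n^{1-o(1)}$ vertices, and the orders between $n^{1/2+o(1)}$ and $n^{1-o(1)}$ are whp absent at any prescribed step. The transition is continuous on the scale $n$, but it is a jump on the logarithmic scale. Under the product rule, the first complex component is polynomially larger than in the classical process and polynomially smaller than under the sum rule.

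Several questions remain. We have not shown that the exponent $1/2$ in Theorem \ref{GAP} is best possible; an upper bound $n^{1/2+o(1)}$ on the fluctuations of $\tau(N)$ is missing. Our constants are far too large to say anything about the values of $n$ used in simulations. For the product rule, we do not know the exact exponent of $S_n^{(1)}$, nor whether some orders are skipped.

\end{document}
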